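\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\title{Finite endomorphisms of the affine plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{exa}[prop]{Example}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\mathbb P}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\begin{abstract}
We describe the proper polynomial maps of $\C^2$ up to automorphisms of the source and of the target. In suitable coordinates, an indecomposable map has a component whose degree is bounded in terms of the topological degree. We also classify the maps of topological degree three: they form four explicit families, each depending on a polynomial in one variable.
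\end{abstract}

\maketitle

\section{Introduction}
Let $\A^2$ be the complex affine plane. The subject of this article is the monoid of \emph{finite endomorphisms} $F=(P,Q)\colon\A^2\to\A^2$. These are the proper polynomial maps of $\C^2$, or the pairs of polynomials such that $\C[x,y]$ is a finite module over $\C[P,Q]$. The rank $d$ of this module is the \emph{topological degree} of $F$. Two such maps $F,F'$ are \emph{equivalent} if $F'=\varphi\circ F\circ\psi$ for some $\varphi,\psi\in\Aut(\A^2)$. We use coordinates $x,y$ on the source and $u,v$ on the target.

We say that $F$ is \emph{indecomposable} if $d\ge2$ and $F$ is not a composition of two finite endomorphisms of smaller topological degree. This is automatic when $d$ is prime.

\medskip

For $d=1$, Jung's theorem \cite{Jun42} says that $F$ is a composition of maps having a component of degree one. For $d=2$, Lamy \cite{Lam05} proved that $F$ is equivalent to $(x,y^2)$, and raised the question of what happens for larger $d$. The maps $(x,y^3+c(x)y)$ show that one cannot hope to bound the degrees of both components. Our main result is that one of the two can be bounded.

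\begin{thm}\label{Thm:Main}
For each $d\ge2$ there is an integer $N(d)$ such that every indecomposable finite endomorphism of $\A^2$ of topological degree $d$ is equivalent to a map $(P,Q)$ with $\deg P\le N(d)$.

In particular, every finite endomorphism of topological degree $d$ is a composition of automorphisms and of at most $\log_2 d$ finite endomorphisms whose first components have degree bounded in terms of $d$.
\end{thm}

Once $P$ is given, $Q$ lies in a free $\C[P]$-module of finite rank (Remark~\ref{Rem:Module}), so the only unbounded data are finitely many polynomials in one variable. The first assertion is false for decomposable maps, already for $d=4$ (Example~\ref{Exa:Decomposable}). We make no attempt to compute $N(d)$.

The closest earlier work is that of Bisi and Polizzi \cite{BP10}, \cite{BP11}. They classified the finite endomorphisms that are Galois covers. They also showed that for each $d\ge3$ there are infinitely many equivalence classes, not all of them containing a map $(x,Q)$, and they considered a description of all classes for $d\ge3$ to be out of reach. Jelonek \cite{Jel14} proved that the branch curve and the topological degree determine a finite map up to finitely many possibilities.

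\medskip

Section~\ref{Sec:Rem} collects what we need on completions of the plane, and Section~\ref{Sec:Main} contains the proof of Theorem~\ref{Thm:Main}. In Section~\ref{Sec:Class} we determine all maps in the first open case, $d=3$.

\begin{thm}\label{Thm:Class}
Every finite endomorphism of $\A^2$ of topological degree $3$ is equivalent to one of the following maps $(P,Q)$, where $c$ is a polynomial in one variable and $\gamma\in\{0,1\}$:
\begin{enumerate}[$i)$]
\item $P=x$ and $Q=y^3+c(P)\,y$;
\item $P=xy$ and $Q=x+y^2+c(P)\,y$;
\item $P=xy^2+\gamma y$ and $Q=x+y+c(P)\,xy$;
\item $P=x^2+y^3+\gamma y$ and $Q=x+c(P)\,y$.
\end{enumerate}
Conversely, each of these maps is finite of topological degree $3$, and satisfies $\C[x,y]=\C[P,Q][y]$.
\end{thm}

Thus a finite cubic extension of polynomial rings in two variables is always generated by one element, which can be taken to be a coordinate. The maps of topological degree $3$ found in \cite{BP10} belong to the families $i)$ and $ii)$. The list has repetitions (for instance when $c=0$), which we do not determine.

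\section{Reminders on completions of $\A^2$}\label{Sec:Rem}
The calculus recalled here is that of splice diagrams \cite{EN85}, \cite{Neu89} and of the valuative tree at infinity \cite{FJ07}, \cite{FJ11}. On normal surfaces we use Mumford's intersection numbers \cite{Mum61}.

\subsection{Vertices and determinants}
A \emph{completion} is a smooth projective surface containing $\A^2$ as the complement of a simple normal crossing divisor, the \emph{boundary}. The boundary is a tree of rational curves which form a basis of the Picard group. Its intersection form is thus unimodular, with exactly one positive eigenvalue.

A \emph{vertex} is a component $E$ of the boundary of a completion, identified with its strict transforms. We write $\deg_E=-\ord_E$. The \emph{path} $[E,G]$ consists of $E$, $G$ and the vertices lying between them in some completion. A \emph{branch} is an irreducible germ of analytic curve at a point of the boundary, not contained in the boundary.

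\begin{defn}
Let $z$ be a point of a vertex $E$. The \emph{part behind $z$} is the connected component through $z$ (possibly empty) of the union of the other boundary curves. We denote by $\delta_z$ the determinant of the opposite of its intersection matrix ($\delta_z=1$ if it is empty). The point $z$ is \emph{negative} if this part is negative definite. It is \emph{linear} if moreover, in some completion, this part is empty or is a chain meeting $E$ at one of its ends.
\end{defn}

The number $\delta_z$ and negativity do not depend on the completion. Every vertex other than $E$, and every branch, lies behind exactly one point of $E$. By unimodularity, the $\delta_z$ for $z\in E$ are pairwise coprime.

Let $Z_E$ be the divisor supported on the boundary which has intersection $1$ with $E$ and $0$ with the other components. It is compatible with pull-back under blow-ups. Cramer's rule gives
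\begin{equation}\label{Eq:Cramer}
Z_E\cdot Z_G=\prod\delta_z,\qquad\text{and in particular}\qquad Z_E^2=\prod_{z\in E}\delta_z .
\end{equation}
The first product runs over the points of the vertices of $[E,G]$ behind which there is no vertex of $[E,G]$. If $Z_E^2>0$, all points of $E$ are negative by the Hodge index theorem.

Let $z\in E$ be negative and let $B$ be a branch behind $z$. We denote by $(B\cdot E)_z>0$ the intersection number obtained after contracting the part behind $z$. The least common denominator of these numbers is $\delta_z$, because unimodularity implies that $E$ generates the discriminant group of this part. For a polynomial $g$ and a vertex $H$, the number $\deg_Hg=Z_H\cdot\overline{\{g=0\}}$ is a sum over the branches of $g=0$, counted with multiplicity. By \eqref{Eq:Cramer}, if $H$ is not behind $z$, then
\begin{equation}\label{Eq:Branch}
B\ \text{ contributes }\ (Z_H\cdot Z_E)\,(B\cdot E)_z\ \text{ to }\deg_Hg .
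\end{equation}

Given coordinates, we denote by $L$ the line at infinity of $\p^2$. A point of a vertex is \emph{inward} if $L$ lies behind it, and \emph{outward} otherwise.

\begin{lem}\label{Lem:Linear}\leavevmode
\begin{enumerate}[$i)$]
\item Let $G$ be a vertex behind a linear point of $E$. The points of $G$ behind which $E$ does not lie are linear, and at most one of them has $\delta_z>1$. This applies in particular to the outward points of any vertex.
\item If $Z_G^2\le0$, there is a vertex $H\in[L,G]$ with $Z_H^2=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Assertion $i)$ holds for the members of a chain, and we use induction on the number of further blow-ups. If $G$ comes from a smooth point of the boundary, the parts in question are empty. If $G$ comes from a node, only one of them is not empty. It consists of an older vertex and of linear parts, all but at most one of which contract to smooth points, so it is linear.

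Assertion $ii)$ holds because the skewness $Z_H^2/(Z_H\cdot Z_L)^2$ decreases from $1$ along $[L,G]$ and takes all intermediate rational values \cite[Appendix A]{FJ07}.
\end{proof}

\subsection{Monomial vertices}
For coprime $a,b\ge0$, the \emph{monomial vertex of weights $(a,b)$} is the vertex $E$ such that $\deg_E$ is the weighted degree with $\deg_Ex=a$, $\deg_Ey=b$. These vertices form a path $\Sigma$. If $a,b>0$, the points of $E$ are those of the curves $x=0$, $y=0$ and $y^a=\lambda x^b$ with $\lambda\in\C^*$. They are linear, with determinants $b$, $a$ and $1$ respectively. We call the first two the \emph{axes} of $E$. The curves $x=0$ and $y=0$ meet $E$ there with intersection numbers $1/b$ and $1/a$.

\begin{lem}\label{Lem:Coord}\leavevmode
\begin{enumerate}[$i)$]
\item Suppose that $\deg_E$ is positive on non-constant polynomials. In suitable coordinates, either $E$ is monomial, or $E$ lies behind a point, other than the axes, of a monomial vertex with both weights $\ge2$.
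\item If all points of $E$ are linear, then $E$ is monomial with positive weights in suitable coordinates.
\item Let $I$ be a path containing a monomial vertex $E$ with positive weights. One can change coordinates, keeping $E$ monomial, so that the following holds: if $\Sigma$ leaves $I$ through a point $z$ of an interior vertex of $I$ with positive weights, then $\delta_z>1$.
\end{enumerate}
\end{lem}
\begin{proof}
$i)$ Minimise $\deg_Ex+\deg_Ey$, and let $G$ be the monomial vertex whose weights $(a,b)$ are proportional to $(\deg_Ex,\deg_Ey)$. If $E\ne G$, then $E$ lies behind a point $y^a=\lambda x^b$. If $a=1$, we get $\deg_E(y-\lambda x^b)<\deg_Ey$, against minimality. The same holds for $b$.

$ii)$ By \eqref{Eq:Cramer} and \eqref{Eq:Branch} we can apply $i)$. The second alternative is excluded by Lemma~\ref{Lem:Linear}.

$iii)$ Suppose that $\delta_z=1$, where $z$ is for instance the axis $y=0$. The weights are then $(1,b)$, and $I$ passes through a point $y=\lambda x^b$. Replacing $y$ with $y-\lambda x^b$ keeps the vertices of $\Sigma\cap I$ monomial and extends $\Sigma\cap I$. The integer $b$ drops at each such step on this side of $E$, so the process stops.
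\end{proof}

\subsection{The action of a finite endomorphism}\label{Sub:Action}
Let $F$ be finite of topological degree $d$. Take a completion of the target in which the union of the boundary and of the branch curve has normal crossings along the boundary, and normalise it in $\C(x,y)$. Along the boundary, this normalisation has only Hirzebruch--Jung singularities. The dual graphs of the two boundaries are trees $\Gamma$ (source) and $\Gamma'$ (target), and $F$ sends vertices to vertices and edges to edges. Any given finite set of vertices appears for a suitable completion. A path starting at $F(E)$ lifts to a path starting at $E$.

For a vertex $E$ of the source, we write $E'=F(E)$. We denote by $e(E)$ the ramification index along $E$, by $f(E)$ the degree of $E\to E'$, and put $m(E)=e(E)f(E)$. The $m(E)$ over a given $E'$ add up to $d$, and
\begin{equation}\label{Eq:Push}
F_*Z_E=e(E)\,Z_{E'},\qquad F^*Z_{E'}=\sum_{F(G)=E'}f(G)\,Z_G .
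\end{equation}
For $z\in E$, we write $z'=F(z)$ and denote by $r_z$ the ramification index of $E\to E'$ at $z$. The local degree of $F$ at $z$ is $m(z)=e(E)r_z$.

\begin{defn}
A point $z\in E$ is \emph{pure} if no other vertex over $E'$ lies behind $z$.
\end{defn}

\begin{lem}\label{Lem:Pure}
Let $z\in E$ be pure.
\begin{enumerate}[$i)$]
\item If $m(z)=1$, then $\delta_z=\delta_{z'}$, and $z$ is linear if and only if $z'$ is.
\item If $z$ is negative, then so is $z'$, and $\delta_z\mid e(E)\delta_{z'}$ and $\delta_{z'}\mid r_z\delta_z$. If $z$ is linear, then so is $z'$.
\item If $G$ lies behind $z$, the points of $G$ behind which $E$ does not lie are pure.
\end{enumerate}
\end{lem}
\begin{proof}
The part behind $z$ is a connected component of the preimage of the part behind $z'$, and $F$ has degree $m(z)$ in its neighbourhood. This gives $i)$ and the negativity in $ii)$.

Contracting the two parts gives a finite map of normal germs with $F^*E'=e(E)E$ and $F_*E=r_zE'$. The divisibilities follow from the projection formula and from the description of $\delta_z$ as a common denominator. The point $z$ is linear exactly when the contracted germ, with boundary $E$, is purely log terminal, and this property descends by the ramification formula \cite[4.15 and 5.20]{KM98}.

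For $iii)$, a lift of $[G',E']$ starting at $G$ has to end at $E$. So $F$ is injective on $[E,G]$ for every $G$ behind $z$.
\end{proof}

\section{Ramification of indecomposable maps and the proof of Theorem~\ref{Thm:Main}}\label{Sec:Main}
We first show that the degree of the Jacobian of an indecomposable map cannot be much smaller than that of the pulled-back discriminant. This bounds the Euler characteristic of the fibres of a component, and then its degree. The use of the Hodge index theorem on fibre products of multiple planes goes back to Kulikov \cite{Kul99}.

\subsection{Covers of ruled surfaces}\label{Sub:Covers}
Let $Y\to T$ be a fibration of a smooth projective surface over a curve, with general fibre $\p^1$. Let $\sigma_0,\dots,\sigma_b$ be distinct sections, with $\sigma_0$ disjoint from the others, and let $n\ge0$ satisfy $\sigma_k^2\ge-n$ for $k\ge1$. Let $\pi\colon S\to Y$ be a finite Galois cover, with $S$ normal, branched only along these sections and in fibres. We assume that its group is a transitive subgroup $W\subset\mathrm{Sym}_d$.

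Let $\Phi$ be a general fibre of $S\to T$. By the Hodge index theorem, $\|\Theta\|=\sqrt{-\Theta^2}$ is a seminorm on the real divisors orthogonal to $\Phi$.

The letter $\rho$ denotes an irreducible curve of $S$ over one of $\sigma_1,\dots,\sigma_b$. Its inertia group $I_\rho$ is cyclic, of order $e_\rho$. For $i\ne j$ we put
\[
R_i=\sum_\rho e_\rho\Big(1-\frac1{|I_\rho\cdot i|}\Big)\rho,\qquad
\bar R=\frac1d\sum_iR_i,\qquad
C_{ij}=\sum_{\rho\,:\,j\in I_\rho\cdot i}e_\rho\,\rho=C_{ji}.
\]
If $\Theta=\sum\theta_\rho\rho$ and $z\in\rho$ lies on a general fibre, we write $\theta_z,e_z,I_z$ for $\theta_\rho,e_\rho,I_\rho$.

Let $\tilde Y\to Y$ be obtained by blowing up points $o$ lying on at least two of the sections, until the sections are disjoint. Each $o$ is a smooth point of its fibre. Intersecting a small bidisc around $o$ with a nearby fibre gives a disc $\mathbb D_o$, which meets exactly the sections through $o$. Let $\mathcal U$ be the family, over all $o$, of the connected components $U$ of $\pi^{-1}(\mathbb D_o)$. We put
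\[
\langle\Theta\rangle_U=\frac1{\deg(U\to\mathbb D_o)}\Big(\sum_{z\in U}\theta_z\Big)^2-\sum_{z\in U}\frac{\theta_z^2}{e_z}.
\]

\begin{lem}\label{Lem:Square}
For every $\Theta=\sum\theta_\rho\rho$ we have
\[
\Theta^2\ \ge\ \sum_{U\in\mathcal U}\langle\Theta\rangle_U-n\sum_{z\in\Phi}\frac{\theta_z^2}{e_z}.
\]
\end{lem}
\begin{proof}
Let $\tilde S$ be the normalisation of $\tilde Y$ in $\C(S)$, and denote strict transforms by a tilde. Along the sections, the branch locus in $\tilde Y$ has normal crossings, so the curves $\tilde\rho$ are disjoint. If $\rho$ lies over $\sigma$, we thus have $e_\rho\tilde\rho^2=\deg(\rho\to\sigma)\,\tilde\sigma^2$. Moreover, $\sigma^2-\tilde\sigma^2$ is the number of points $o$ on $\sigma$. Hence
\[
\tilde\Theta^2\ \ge\ -n\sum_{z\in\Phi}\frac{\theta_z^2}{e_z}-\sum_{U\in\mathcal U}\sum_{z\in U}\frac{\theta_z^2}{e_z}.
\]

The pull-back to $\tilde S$ of the total exceptional divisor of $o$ is a sum of connected divisors $V_s$, one for each point $s$ over $o$ in the corresponding normalisation. By the projection formula the $V_s$, for all $o$ and $s$, are pairwise orthogonal, and $V_s^2=-k_s$, where $k_s$ is the local degree at $s$. Now $\Theta^2$ is the maximum of $(\tilde\Theta+V)^2$ over the real exceptional divisors $V$. Restricting to combinations of the $V_s$, we get
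\[
\Theta^2\ \ge\ \tilde\Theta^2+\sum_s\frac{(\tilde\Theta\cdot V_s)^2}{k_s}.
\]
The number $\tilde\Theta\cdot V_s$ is the sum of the $\theta_z$ over the components $U$ close to $s$. A normal germ stays connected when a curve is removed, so the monodromy around the fibre of $o$ permutes these components transitively. It preserves their degree and the sum $\sum_{z\in U}\theta_z$. The term of $s$ is therefore the sum of $(\sum_{z\in U}\theta_z)^2/\deg(U\to\mathbb D_o)$ over these components.
\end{proof}

\begin{prop}\label{Prop:Key}
Suppose that $R_1\ne0$ and that, whenever $C_{1j}\ne0$, the graph on $\{1,\dots,d\}$ with edges $\{w(1),w(j)\}$, $w\in W$, is connected. Put $\xi=16d^6/(1+16d^6)$. Then
\[
\|R_1-\bar R\|^2\le\xi\,\bar R^2+2\,d!\,nb .
\]
\end{prop}
\begin{proof}
Put $\epsilon_z=|I_z\cdot1|$, and let $a_z=e_z(1-1/\epsilon_z)$ be the coefficients of $R_1$. Choose $j$ with $C_{1j}\cdot\Phi$ maximal. Since $R_1\le\sum_iC_{1i}$, the divisor $\Theta=R_1-\lambda C_{1j}$ is orthogonal to $\Phi$ for some $\lambda\in(0,d)$. Its coefficients satisfy $|\theta_z|\le2d\,a_z$, so $\theta_z^2/e_z\le4d^2a_z$.

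Let $U\in\mathcal U$, and let $\bar U$ be its image in the quotient of $S$ by the stabiliser of $1$. It is a connected cover of a disc, of some degree $k\le d$, with ramification index $\epsilon_z$ at the image of $z$. By Riemann--Hurwitz, its total ramification $r$ is at least $k-1$. Since $\sum_{z\in U}a_z=\frac rk\deg(U\to\mathbb D_o)$, we have
\[
\langle R_1\rangle_U=\sum_{z\in U}a_z\Big(\frac rk-1+\frac1{\epsilon_z}\Big).
\]

Suppose that $\bar U$ has at least two ramification points. If $\epsilon_z<k$, the bracket is at least $1/\epsilon_z-1/k$. If $\epsilon_z=k$, then $r\ge k$ and the bracket is at least $1/k$. Thus
\[
\langle R_1\rangle_U\ge\frac1{d^2}\sum_{z\in U}a_z,\qquad\langle\Theta\rangle_U\ge-4d^2\sum_{z\in U}a_z .
\]

Otherwise $\langle R_1\rangle_U=\langle\Theta\rangle_U=0$. This is clear if $\bar U$ is unramified. If it has one ramification point, this point is totally ramified. The points $z\in U$ above it form a whole fibre of $U\to\mathbb D_o$, and for each of them $I_z\cdot1$ is the orbit of $1$ under the stabiliser of $U$. So each of the two divisors has a constant coefficient on this fibre and is zero elsewhere on $U$. The fibre has $\deg(U\to\mathbb D_o)/e_z$ points, which gives the vanishing.

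Let $M$ be the sum of the numbers $\sum_{z\in U}a_z$ over the $U$ of the first kind. As $\sum_{z\in\Phi}e_z\le d!\,b$, Lemma~\ref{Lem:Square} gives
\[
R_1^2\ge M/d^2-d!\,nb,\qquad\|\Theta\|^2\le4d^2(M+d!\,nb).
\]
Hence $\|R_1-\lambda C_{1j}\|^2\le4d^4K$, where $K=R_1^2+2\,d!\,nb$. Exchanging $1$ and $j$ gives the same bound for $R_j-\lambda C_{1j}$. So $\|R_1-R_j\|\le4d^2\sqrt K$. The graph being connected, we get $\|R_1-R_i\|\le4d^3\sqrt K$ for all $i$, and therefore $\|R_1-\bar R\|^2\le16d^6K$. Finally, $R_1-\bar R$ is orthogonal to the $W$-invariant divisors, so $R_1^2=\bar R^2-\|R_1-\bar R\|^2$. The result follows.
\end{proof}

\subsection{The Jacobian and the discriminant}
Let $J\in\C[x,y]$ be the Jacobian of $F$. Its norm $\Delta\in\C[u,v]$ is the discriminant of $F$. It is not constant if $d\ge2$, since $\C^2$ is simply connected. For a vertex $E$ of the target, we put $\kappa(E)=-1-\ord_E(du\wedge dv)$. If $E=F(L)$ and $e=e(L)$, then
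\begin{equation}\label{Eq:Kappa}
e\,\kappa(E)=2+\deg J,\qquad e\deg_E\Delta=\deg(\Delta\circ F).
\end{equation}

\begin{prop}\label{Prop:Jacobian}
Let $F$ be indecomposable of topological degree $d$, and let $E=F(L)$. Then
\[
\frac{d\,\deg J}{\deg(\Delta\circ F)}\ \ge\ 1-\sqrt{\xi+2d\cdot d!\;\frac{\deg\Delta\cdot Z_E^2}{(\deg_E\Delta)^2}}\ .
\]
\end{prop}
\begin{proof}
Let $\Omega$ be the Galois closure of $\C(x,y)$ over $\C(u,v)$. Its group is $W\subset\mathrm{Sym}_d$, and $\C(x,y)$ is the field fixed by the stabiliser of $1$. The statement is invariant under linear changes of $(u,v)$, and we make a general one. Then $\deg_v\Delta=\deg\Delta$, we have $\deg_Eu=\deg_Ev>0$, and $\C(u)$ is algebraically closed in $\Omega$ by Bertini's theorem.

\smallskip
{\it Construction of the cover.} Let $\mathbb F_1\to\p^1$ be the pencil of lines defined by $u$. Choose a finite cover $T\to\p^1$, of some degree $n$, over which the curve $\Delta=0$ splits into sections $\sigma_1,\dots,\sigma_b$, where $b\le\deg\Delta$. We also require the ramification indices $n_t$ at the points $t$ over $\infty$ to be divisible by $\deg_Eu$. On $Y_0=\mathbb F_1\times_{\p^1}T$, these sections have self-intersection $n$ and are disjoint from the pull-back $\sigma_0$ of the exceptional section.

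By Abhyankar's lemma, each extension of $\ord_E$ to $\C(Y_0)$ has multiplicity one in the fibre of some $t$. It is thus reached by successively blowing up smooth points of this fibre, outside $\sigma_0$. The pull-back of $du\wedge dv$ has a pole of order $2n_t+1$ along the fibre of $Y_0$, and the order drops by one at each blow-up. Since $\kappa(E)>0$, fewer than $2n_t$ blow-ups are needed. Let $Y\to Y_0$ consist of these blow-ups, for all extensions. The centres lying on a given section over $t$ belong to one such sequence, so $\sigma_k^2\ge n-\sum_t2n_t=-n$ on $Y$. Let $S$ be the normalisation of $Y$ in $\Omega\cdot\C(T)$. We are in the situation of \S\ref{Sub:Covers}, and $R_1\neq0$.

\smallskip
{\it Connectedness.} Suppose that $C_{1j}\ne0$ and that the graph of Proposition~\ref{Prop:Key} is not connected. The stabiliser of the component of $1$ defines a factorisation $\A^2\to V\to\A^2$ of $F$, where $V$ is normal and $V\to\A^2$ has degree $\ge2$. Some element of an inertia group $I_\rho$ sends $1$ to $j$, so $\A^2\to V$ is ramified along a curve.

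A normal affine surface which is a finite image of $\A^2$ is isomorphic to $\A^2/\Lambda$, for some finite group $\Lambda\subset\GL_2(\C)$ acting freely outside the origin (\cite{Miy86}, \cite{GS85}). The complement of a finite set in $\C^2$ is simply connected, so $\A^2\to V$ lifts to a finite map $\A^2\to\A^2$. This lift is ramified, so it has topological degree $\ge2$. Hence $F$ is decomposable, a contradiction. So Proposition~\ref{Prop:Key} applies.

\smallskip
{\it Intersection with a line.} Let $S^\circ\subset S$ be the preimage of the affine plane. The $d$ conjugates of $(x,y)$ give finite maps $p_i\colon S^\circ\to\A^2$ of degree $\nu=n|W|/d\ge n$, and $R_i$ is the closure of the divisor of $p_i^*J$. Let $\ell_i$ be the closure of the preimage by $p_i$ of a general line $\ell$, and put $\bar\ell=\frac1d\sum\ell_i$. The extensions of $\ord_L$ are curves of $S$, and $\ell_i$ leaves $S^\circ$ only at general points of these curves. So the intersection numbers of $\ell_i$ can be computed in $S^\circ$. The cycle $F_*\ell$ meets the boundary only at a general point of $E$, with multiplicity $e$, so the pull-back of its equation has degree $e^2Z_E^2$. We obtain
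\[
\ell_1^2=\nu,\qquad\ell_1\cdot R_1=\nu\deg J,\qquad
\bar\ell\cdot\bar R=\frac\nu d\,e\deg_E\Delta,\qquad
\bar\ell^{\,2}=\frac\nu d\,e^2Z_E^2 .
\]
Now $\|\ell_1-\bar\ell\|^2=\bar\ell^{\,2}-\ell_1^2<\bar\ell^{\,2}$, and $\bar\ell^{\,2}\bar R^2\le(\bar\ell\cdot\bar R)^2$ by the Hodge index theorem. The Cauchy--Schwarz inequality and Proposition~\ref{Prop:Key} give
\[
\ell_1\cdot R_1=\bar\ell\cdot\bar R+(\ell_1-\bar\ell)\cdot(R_1-\bar R)
\ \ge\ \bar\ell\cdot\bar R-\sqrt{\xi(\bar\ell\cdot\bar R)^2+2\,d!\,nb\,\bar\ell^{\,2}}\ .
\]
It remains to divide by $\bar\ell\cdot\bar R$.
\end{proof}

\begin{cor}\label{Cor:Euler}
An indecomposable finite endomorphism of topological degree $d$ is equivalent to a map $(P,Q)$ such that $-\chi(C)$ is bounded above in terms of $d$, where $C$ is a general fibre of $P$.
\end{cor}
\begin{proof}
Apply Lemma~\ref{Lem:Coord}$\,i)$ to $E=F(L)$. We get coordinates $u,v$ and a monomial vertex $G$ of weights $0<p\le q$, such that either $E=G$, or $2\le p<q$ and $E$ lies behind a point $z\in G$ other than the axes. Put $D=\deg_G\Delta$ and $\mu=\deg_E(u)/p$. We claim that
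\begin{equation}\label{Eq:Compare}
\kappa(E)\le\mu(p+q),\qquad Z_E^2\le\mu^2pq,\qquad\deg_E\Delta\ge\mu D/6 .
\end{equation}

This is clear if $E=G$. Otherwise, we work on a toric completion containing $G$. There $E$ has centre $z$ and $\ord_E(G)=\mu$. The divisor $Z_E-\mu Z_G$ is exceptional over $z$, which gives the second inequality. If $A\ge0$ is the log discrepancy of $E$ with respect to the boundary $G$, then $\kappa(E)=\mu(p+q)-A$. This gives the first inequality, and $A<\mu(p+q)$ by \eqref{Eq:Kappa}. The closure $B$ of $\Delta=0$ satisfies $(B\cdot G)_z\le D/pq$ by \eqref{Eq:Branch}. So $G+\frac{pq}{D}B$ is log canonical at $z$ by inversion of adjunction \cite[5.50]{KM98}, and
\[
\deg_E\Delta=\mu D-\ord_E(B)\ge\mu D-\frac{AD}{pq}\ge\mu D\Big(1-\frac1p-\frac1q\Big)\ge\frac{\mu D}6 .
\]

We also have $\deg\Delta\le D/p$. With $w=D/q$, Proposition~\ref{Prop:Jacobian}, \eqref{Eq:Kappa} and \eqref{Eq:Compare} give
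\[
\frac{12d}{w}\ \ge\ 1-\sqrt{\xi+\frac{72\,d\cdot d!}{w}}\ .
\]
As $\xi<1$, this bounds $w$ in terms of $d$. By Riemann--Hurwitz, $-\chi(C)=\deg_v\Delta-d\le w-d$.
\end{proof}

\subsection{From the Euler characteristic to the degree}
A bound on $\chi(C)$ alone does not bound the degree of $P$, as $P=x^ay^b$ shows. We will use the finiteness of $(P,Q)$ once more. The Newton polygon procedure below is the usual one; see \cite{CD18} for a detailed study in terms of the genus.

Let $(P,Q)$ be finite of topological degree $d$, let $C=\{P=c\}$ be a general fibre, and write $l_E=\deg_EP$. On a completion where $P$ extends to a morphism to $\p^1$, let $E^\circ$ be $E$ minus the other boundary curves. A'Campo's formula \cite{AC75}, for the fibre over $\infty$, reads
\[
\chi(C)=\sum_{l_E>0}l_E\,\chi(E^\circ).
\]
By a \emph{base point} we mean a point $z$ of the closure of $C$, in some completion, which lies on a single boundary curve $E$, with $l_E>0$. We denote by $h(z)$ the intersection number of $\overline C$ and $E$ at $z$, and by $-\omega(z)$ the contribution to the above sum of the vertices over $z$.

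Take local coordinates $t,s$ at $z$ with $E=\{t=0\}$. The Newton polygon of $P-c$ descends from $(-l_E,h(z))$ to a point $(-l',0)$ with $l'\ge0$. An edge $\varepsilon$ with primitive direction $(\eta,-q)$ defines a vertex, with $\ord t=q$ and $\ord s=\eta$, along which $P$ has a pole of some order $l_\varepsilon\ge0$.

\begin{itemize}
\item If $l_\varepsilon>0$, we call $\varepsilon$ \emph{polar}. Then $\overline C$ meets this vertex in $n_\varepsilon\ge1$ base points $z_1$, and $\sum h(z_1)$ is the lattice length of $\varepsilon$.
\item If $l_\varepsilon=0$, then $\varepsilon$ is the last edge and ends at the origin. \emph{Its height is at most $d$.} Indeed, $P(t,0)$ is bounded, so $Q(t,0)$ has a pole by properness. Hence $Q$ has a pole of order $\ge q$ along this vertex. The curve $\overline C$ meets it in as many general points as the lattice length of $\varepsilon$, and $Q$ has degree $d$ on $C$.
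\end{itemize}

The toric modification given by the polygon yields
\begin{equation}\label{Eq:Omega}
\omega(z)=\sum_{\varepsilon\ \mathrm{polar}}\Big(n_\varepsilon l_\varepsilon+\sum_{z_1}\omega(z_1)\Big)-l' .
\end{equation}
If $l'>0$, the last edge has $l_\varepsilon=ql'$. If moreover $q=n_\varepsilon=1$, a substitution $s\mapsto s-\lambda t^\eta$ lowers $l'$. We make such substitutions as long as possible. Then
\begin{equation}\label{Eq:Omega2}
\omega(z)\ge\sum_{\varepsilon\ \mathrm{polar}}\Big(\frac12n_\varepsilon l_\varepsilon+\sum_{z_1}\omega(z_1)\Big).
\end{equation}
In particular $\omega(z)\ge0$, by induction on the number of base points infinitely near to $z$.

\begin{lem}\label{Lem:Local}
The number of polar edges, the $l_\varepsilon$, and the lattice lengths of the polar edges are bounded in terms of $d$ and $\omega(z)$. The number $h(z)$ is bounded in terms of $d$, $\omega(z)$ and $l_E$.
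\end{lem}
\begin{proof}
We use induction on $\omega(z)$. By \eqref{Eq:Omega2}, the number of polar edges, the $n_\varepsilon$ and the $l_\varepsilon$ are at most $2\omega(z)$, and $\omega(z_1)<\omega(z)$. So the $h(z_1)$ are bounded, which proves the first assertion.

If a polar edge has lower end $(-k,j)$, then $k\ge1$ and
\[
q\le qk=l_\varepsilon+\eta j\le l_\varepsilon+l_E\,j .
\]
Its height is thus bounded as soon as $j$ is. The lowest polar edge has $j\le d$, and we conclude by going up the polygon. If there is no polar edge, then $h(z)\le d$.
\end{proof}

\begin{prop}\label{Prop:Degree}
In coordinates where $D=\deg P$ is minimal, $D$ is bounded in terms of $d$ and of an upper bound for $-\chi(C)$.
\end{prop}
\begin{proof}
If $\overline C\subset\p^2$ meets $L$ in $z_1,\dots,z_n$, then $-\chi(C)=(n-2)D+\sum\omega(z_i)$. This settles the case $n\ge3$.

$a)$ Suppose that $n=2$, so that $h(z_1)+h(z_2)=D$ and the $\omega(z_i)$ are bounded. Let $(-k_i,j_i)$ be the lowest vertex, other than the origin, of the polygon at $z_i$. We have $k_i\ge1$ and $j_i\le d$. The number $k_ih(z_i)-j_iD\ge0$ is twice the area of the triangle spanned by this vertex, the top vertex and the origin. It vanishes only if $(k_i,j_i)=(D,h(z_i))$. By convexity, it is at most the sum over the polar edges of $l_\varepsilon$ times the lattice length. By Lemma~\ref{Lem:Local}, it is at most some bounded number $A$. Hence
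\[
0\le1-\frac{j_1}{k_1}-\frac{j_2}{k_2}\le\frac{2A}D .
\]
If the middle term is zero, then $D=j_1+j_2\le2d$. Otherwise it has a positive lower bound depending only on $d$, because $j_1,j_2\le d$. So $D$ is bounded.

$b)$ Suppose that $n=1$. We can assume that the leading form of $P$ is $x^D$, and we start with $t=1/y$, $s=x/y$. The first edge $\varepsilon$ begins at $(-D,D)$, so $l_\varepsilon=aD$ with $a=q-\eta\ge0$. Its vertex is the monomial vertex of weights $(a,q)$; this is not affected by the substitutions made on $s$. If $a=0$, then $P\in\C[x]$ and $D\le d$. Otherwise $1\le a<q$ and $l'\le l_\varepsilon/q$, so \eqref{Eq:Omega} gives
\begin{equation}\label{Eq:OnePoint}
-\chi(C)\ge aD\Big(n_\varepsilon-\frac1a-\frac1q\Big).
\end{equation}
The bracket is at least $1/6$, unless $n_\varepsilon=a=1$. In that case, the leading form of $P$ for the weights $(1,q)$ is a multiple of $x^j(y-\lambda x^q)^k$, with $k\ge1$ and $j+qk=D$. Taking $y-\lambda x^q$ as a new coordinate lowers $D$, which is impossible.
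\end{proof}

\begin{proof}[Proof of Theorem~$\ref{Thm:Main}$]
The first assertion follows from Corollary~\ref{Cor:Euler} and Proposition~\ref{Prop:Degree}. The second follows from the first, because the topological degree is multiplicative.
\end{proof}

\begin{rem}\label{Rem:Module}
The polynomials having poles of order at most $d$ at the punctures of a general fibre of $P$ form a $\C[P]$-module containing $Q$. It has finite rank by Riemann--Roch. It is free, being a submodule of the free $\C[P]$-module $\C[x,y]$.
\end{rem}

\begin{exa}\label{Exa:Decomposable}
The map $F_n=\big((y^2+x^n)^2,\ x+(y^2+x^n)^3\big)$ is a composition of two double covers. Its branch curve contains the curve with birational parametrisation $t\mapsto(t^{2n},t+t^{3n})$. The Newton polygon of a coordinate is a right triangle in which one leg divides the other, so its leading form for the weights $(2,3)$ is a power of $u$ or of $v$. Every coordinate thus has degree $\ge2n$ along this curve. So $-\chi(C)\ge2n-4$ for every map $(P,Q)$ equivalent to $F_n$, and the minimum of $\deg P$ tends to infinity with $n$.
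\end{exa}

\section{Classification in topological degree three and the proof of Theorem~\ref{Thm:Class}}\label{Sec:Class}
In this section $F$ has topological degree $3$. We compare determinants on the two trees of \S\ref{Sub:Action}, as Domrina and Orevkov \cite{DO98} did for maps with constant Jacobian. There are two cases, depending on whether some vertex has $m(E)=3$.

\subsection{The case of a totally ramified vertex}
We say that $P$ has \emph{one place at infinity} if the curve $P=0$ is reduced and has exactly one branch.

\begin{prop}\label{Prop:CaseI}
If some vertex has $m(E)=3$, then $F$ is equivalent to a map $(P,Q)$ where $P$ has one place at infinity.
\end{prop}
\begin{proof}
Take a tree $\Gamma$ containing $L$ and such a vertex, and choose $E\in\Gamma$ with $m(E)=3$ as close as possible to $L$. All points of $E$ are pure. If $E\ne L$, the inward point has $m(z)<3$, since otherwise the next vertex would have $m=3$. So $f(E)=3$, and every point of $E'$ has an outward preimage. The latter also holds if $E=L$. By Lemmas~\ref{Lem:Linear}, \ref{Lem:Pure} and \ref{Lem:Coord}, we can assume that $E'$ is monomial with positive weights $(a,b)$.

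By \eqref{Eq:Push} we have $f(E)^2Z_E^2=3ab$, so $f(E)=3$ also if $E=L$. Thus $e(E)=1$ and $Z_E^2=ab/3$. We can assume that $3$ divides $b$, and so not $a$.

Let $z\in E$ lie over the axis $u=0$. If $r_z=1$, then $\delta_z=b$, which does not divide $ab/3$. So there is only one such point, and $r_z=3$. It is then outward, and $\delta_z$ divides $b$ by Lemma~\ref{Lem:Pure}. As it also divides $ab/3$, it divides $b/3$. All branches of $P=0$ lie behind $z$, and their intersection numbers with $E$ add up to $3/b$. Each of them is at least $1/\delta_z\ge3/b$. So there is only one branch, and it has multiplicity one.
\end{proof}

\subsection{The case without totally ramified vertex}
We now assume that $m(E)\le2$ for all vertices. The vertices and edges of $\Gamma'$ having exactly two preimages form a subgraph $\Gamma'_2$. Since $\chi(\Gamma)=3\chi(\Gamma')-\chi(\Gamma'_2)$, it has two connected components. Let $I'=[E_1',E_2']$ be the shortest path between them. Over $E_i'$ there are two vertices $E_i$ and $\hat E_i$, with $m(E_i)=2$ and $m(\hat E_i)=1$. As $\Gamma$ has no cycle, the three lifts of $I'$ are
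\[
[\hat E_2,E_1],\qquad I=[E_1,E_2],\qquad[E_2,\hat E_1].
\]
Two lifts start at $E_i$, so $e(E_i)=1$ and $f(E_i)=2$.

A \emph{side point} is a point of a vertex of $I$ behind which there is no vertex of $I$. All side points are pure. The side points of $E_i$ map onto $E_i'$. At an interior vertex $G$ of $I$ we have $m(G)=1$, and behind each of the two points of $G$ along $I$ there is another vertex over $G'$. Lifting paths from these two vertices, we see:
\begin{itemize}
\item[$(*)$] the preimage of any curve of the target has a branch behind each of the two points of $G$ along $I$.
\end{itemize}

\begin{lem}\label{Lem:Position}
All points of all vertices of $I'$ are linear. In suitable coordinates $x,y$, all monomial vertices with positive weights are interior to $I$.
\end{lem}
\begin{proof}
$a)$ We have $Z_{E_i}^2\le0$. Otherwise all points of $E_i$ are negative, and \eqref{Eq:Cramer} and \eqref{Eq:Push} give
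\[
Z_{E_i'}^2=2Z_{E_i}^2+Z_{E_i}\cdot Z_{\hat E_i}>2Z_{E_i}^2 .
\]
But by Lemma~\ref{Lem:Pure}$\,ii)$ each determinant at $E_i'$ divides $2Z_{E_i}^2$. These determinants are pairwise coprime, so $Z_{E_i'}^2$ divides $2Z_{E_i}^2$, a contradiction.

$b)$ Let $G_0$ be the vertex of $I$ closest to $L$. We claim that $Z_{G_0}^2>0$. Otherwise there is $H\in[L,G_0]$ with $Z_H^2=0$. Its inward point has determinant $0$, and is pure by Lemma~\ref{Lem:Pure}$\,iii)$. So $Z_H\cdot F^*Z_{H'}=0$ by \eqref{Eq:Cramer}, and $Z_{H'}^2=0$ by \eqref{Eq:Push}. By the Hodge index theorem, $F^*Z_{H'}$ is proportional to $Z_H$. This means that $m(H)=3$, which is excluded.

By $a)$, the vertex $G_0$ is therefore interior to $I$. So the side points of $E_1$ and $E_2$ are outward, hence linear, and all points of $E_1'$ and $E_2'$ are linear. Applying Lemma~\ref{Lem:Linear}$\,i)$ from both ends of $I'$, we get the first assertion.

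$c)$ Let $G$ be interior to $I$ with $Z_G^2>0$, and let $z$ be a side point of $G$. We claim that $\delta_z=1$. Choose $u,v$ such that $G'$ is monomial. Its weights are $\deg_GP$ and $\deg_GQ$. By $(*)$, \eqref{Eq:Cramer} and \eqref{Eq:Branch}, both are at least $2\delta_z$. But $\delta_z=\delta_{z'}$ is either $1$ or one of these weights.

$d)$ The side points of $G_0$ are linear by Lemma~\ref{Lem:Pure}$\,i)$, and its two other points are outward. So $G_0$ is monomial in suitable coordinates. We apply Lemma~\ref{Lem:Coord}$\,iii)$ to $G_0$ and $I$. By $a)$ and $c)$, the path $\Sigma$ cannot leave $I$ at a vertex with positive weights.
\end{proof}

\begin{prop}\label{Prop:CaseII}
The map $F$ is equivalent to a map $(P,Q)$ with $\deg_xP=1$ and $\deg_yP\in\{1,2\}$, where the leading form of $P$ is $xy^{\deg_yP}$.
\end{prop}
\begin{proof}
We take the coordinates $x,y$ of Lemma~\ref{Lem:Position}, and assume that $E_1$ lies behind the point $x=0$ of $L$. We choose $u,v$ such that $L'$ is monomial and such that Lemma~\ref{Lem:Coord}$\,iii)$ holds for $I'$. By $(*)$ the weights of $L'$ are at least $2$. The side points of $L$ have determinant $1$, so $I'$ passes through the two axes of $L'$. The leading forms of $P$ and $Q$ are thus, up to scalars,
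\[
x^\alpha y^{\alpha'}\quad\text{and}\quad x^\beta y^{\beta'},\qquad\alpha,\alpha',\beta,\beta'\ge1 .
\]
We have $|\alpha'\beta-\alpha\beta'|=f(L)=1$. Exchanging $u$ and $v$ if needed, we assume that
\begin{equation}\label{Eq:Det}
\alpha'\beta-\alpha\beta'=1 .
\end{equation}
Then $E_1'$ lies behind the axis $v=0$ of $L'$.

Let $G$ be the last vertex of $[L,E_1]$ such that $G'$ is monomial, and let $(p,q)$ be the weights of $G'$. They are positive, by Lemma~\ref{Lem:Position}. The side points of the vertices preceding $G$ do not map to axes. So they have determinant $1$, and no branch of $PQ=0$ lies behind them. Hence $\tau=Z_L\cdot Z_G$ is the product of the determinants of the outward points of $G$, and at most one of these exceeds $1$. By \eqref{Eq:Branch},
\begin{equation}\label{Eq:AlphaBeta}
\alpha=\tau\sum_z(\{P=0\}\cdot G)_z,\qquad\beta=\tau\sum_z(\{Q=0\}\cdot G)_z,
\end{equation}
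where $z$ runs over the outward points of $G$. The same formula gives $p=\alpha Z_G^2/\tau+\alpha'\tau$ and $q=\beta Z_G^2/\tau+\beta'\tau$, so that $\tau=\beta p-\alpha q$. We distinguish two cases.

$a)$ Suppose that $G=E_1$. The axis $u=0$ has exactly one outward preimage, with $r_z=1$ and $\delta_z=q$. All preimages of the axis $v=0$ are outward. So \eqref{Eq:AlphaBeta} reads $\alpha=\tau/q$ and $\beta=2\tau/p$. If $q>1$, then $\tau=q$ and $\alpha=1$. If $q=1$, then $\beta p=2\alpha$, and $\beta$ divides $2$ by \eqref{Eq:Det}. Thus
\[
\alpha=1\quad\text{or}\quad\beta\le2 .
\]

$b)$ Suppose that $G\ne E_1$. By the choice of $u,v$, the axis $v=0$ of $G'$ has determinant $p>1$. Since $E_1'$ lies behind neither axis, Lemma~\ref{Lem:Linear}$\,i)$ gives $q=1$. The side point of $G$ over $v=0$ has determinant $p$, so $\tau=p$, and it contributes $1$ to $\beta$. By $(*)$, the outward point along $I$ contributes at least $p$. Thus
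\[
\alpha=p(\beta-1)\quad\text{with}\quad2\le p<\beta,\qquad\text{and in particular }\alpha>\beta .
\]

The same alternative holds on the side of $E_2$, with $(\beta',\alpha')$ in place of $(\alpha,\beta)$. Suppose that $b)$ holds on the side of $E_1$. Then $\alpha'>\beta'$ by \eqref{Eq:Det}. So $a)$ holds on the other side, and this forces $\beta'=1$. By \eqref{Eq:Det}, $\beta$ divides $\alpha+1=p\beta-(p-1)$, which is impossible as $2\le p<\beta$. By symmetry, $a)$ holds on both sides:
\[
(\alpha=1\text{ or }\beta\le2)\qquad\text{and}\qquad(\beta'=1\text{ or }\alpha'\le2).
\]
If $\alpha=\beta'=1$, then $\alpha'\beta=2$. If $\beta,\alpha'\le2$, then $\alpha\beta'\le3$, so $\alpha=1$ or $\beta'=1$. In all cases, either $\alpha=1$ and $\alpha'\le2$, or $\beta'=1$ and $\beta\le2$. Exchanging the variables and the components, we can assume the former.

Finally, $P=0$ has no branch behind a side point of an interior vertex of $I$. By Lemma~\ref{Lem:Position}, the leading form of $P$ is then a monomial for all positive weights. So $\deg_xP=\alpha$ and $\deg_yP=\alpha'$.
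\end{proof}

\subsection{Normal forms}
We use the following results of Abhyankar and Moh (\cite{AM73}, see also \cite{Suz99}). Let $P$ have one place at infinity and degree $\ge2$. Then every $P-\lambda$ has one place at infinity. Moreover, there are polynomials $g_0,\dots,g_k$ (a coordinate and approximate roots of $P$), each of degree $<\deg P$ and with one place at infinity, such that $\C[x,y]$ has a $\C[P]$-basis of monomials in the $g_i$ whose pole orders on a general fibre of $P$ are pairwise distinct.

\begin{lem}\label{Lem:OnePlace}
If $P$ has one place at infinity, then $F=(P,Q)$ is equivalent to a map of family $i)$ or $iv)$.
\end{lem}
\begin{proof}
We use induction on $\deg P$, which we can assume to be minimal under automorphisms. The general fibre $C$ of $P$ has one puncture, at which $Q$ has a pole of order $3$.

If $C$ has genus $0$, we can assume that $P=x$ (\cite{AM75}, \cite{Suz74}). Then $Q$ is a cubic in $y$ with constant leading coefficient. Completing the cube and subtracting a polynomial in $x$, we get $i)$.

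If $C$ has genus $1$, then $P$ is a Weierstrass cubic. This is known (see \cite{Neu89}), and also follows from \eqref{Eq:OnePoint}. Indeed, $n_\varepsilon=1$ and $2\le a<q\le D$, so $1\ge\frac Dq(aq-a-q)$ and $(a,q,D)=(2,3,3)$. After renaming the variables, we can thus assume that $P=x^2+y^3+\gamma y$ with $\gamma\in\{0,1\}$. The pole order gives $Q=c_0(P)+c_1(P)y+c_2(P)x$. Since $F$ is flat, $Q$ has degree $3$ on every fibre of $P$. So $c_2$ has no root, and we get $iv)$.

If $C$ has genus $\ge2$, no polynomial has pole order $1$ or $2$ on $C$. Hence $Q=c_0(P)+c_1(P)g_i$ for some $i$. As $Q$ is constant on no fibre, $c_1$ has no root. So $F$ is equivalent to $(g_i,P)$, and we conclude by induction.
\end{proof}

\begin{lem}\label{Lem:Bidegree}
If $P$ is as in Proposition~$\ref{Prop:CaseII}$, then $F=(P,Q)$ is equivalent to a map of family $i)$, $ii)$ or $iii)$.
\end{lem}
\begin{proof}
After affine changes of $x$, $y$ and $u$, we have $P=xg(y)+h(y)$, where either $g=y$ and $h=0$, or $g\in\{y^2,\,y(y-1)\}$ and $h=\gamma y$. The monomials not divisible by $xy^{\deg g}$ form a $\C[P]$-basis of $\C[x,y]$, so
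\[
Q=k(P,y)+\sum_{i=1}^n x^i\,l_i(P,y),\qquad\deg_yl_i<\deg g,\quad l_n\ne0 .
\]
A general fibre $P=u$ is the $y$-line minus the roots of $g$, with $x=(u-h)/g$. On it, $Q$ has degree $3$ and a pole at each puncture.

We can assume that $n=1$. If $g=y$, the pole at $y=0$ has order $n\le2$, and we exchange $x$ and $y$ if $n=2$. If $g=y^2$, the pole at $y=0$ has order $\ge2n-1$. If $g=y(y-1)$, the three poles are simple and one of them has order $n$.

So $Q=k(P,y)+x\,l(P,y)$. If $y_0$ is a root of $g$, then $P$ is constant on the line $y=y_0$, so $Q$ is not, and $l(u,y_0)\ne0$ in $\C[u]$. Counting poles, we find $\deg_yk=3-\deg g$. The polynomial
\[
\Psi(u,v,y)=g(y)\big(k(u,y)-v\big)+l(u,y)\big(u-h(y)\big)
\]
is irreducible, cubic in $y$, and vanishes at $(P,Q,y)$. As $y$ is integral over $\C[P,Q]$, the leading coefficient of $\Psi$ in $y$, which is that of $k$, is constant.

Suppose that $l(u_0,y_0)=0$ for a root $y_0$ of $g$. Then $\Psi(u_0,v,y_0)=0$ for all $v$. The map $(P,Q,y)$ onto the surface $\Psi=0$ is finite, hence surjective, so $F$ maps the line $y=y_0$ onto the line $u=u_0$. But then $Q=k(u_0,y_0)$ on this line, a contradiction. So $l(u,y_0)$ is a non-zero constant.

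We now subtract a polynomial in $P$ from $Q$ and rescale. If $g=y$, we get $ii)$. If $g=y^2$, we get $iii)$. If $g=y(y-1)$, we get $Q=x\,l(y)+y$ with $\deg l\le1$. Then $Q$ is either a coordinate or has leading form $xy$ up to a scalar, and exchanging $P$ and $Q$ leads to $i)$ or $ii)$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{Thm:Class}$]
The first assertion follows from Propositions~\ref{Prop:CaseI} and~\ref{Prop:CaseII}, together with Lemmas~\ref{Lem:OnePlace} and~\ref{Lem:Bidegree}.

Conversely, write $u=P$, $v=Q$ and $c=c(u)$. In the four families we have
\[
\begin{array}{rll}
i)& y^3+cy-v=0, & x=u;\\
ii)& y^3+cy^2-vy+u=0, & x=v-y^2-cy;\\
iii)& y^3-vy^2+(u-\gamma y)(1+cy)=0,\quad & x=(1-cy)(v-y)+c^2(u-\gamma y);\\
iv)& y^3+\gamma y+(v-cy)^2-u=0, & x=v-cy .
\end{array}
\]
So $\C[x,y]=\C[P,Q][y]$ is finite over $\C[P,Q]$. Each of the four monic cubics is irreducible in $\C[u,v,y]$. The first three are linear in $v$ with coprime coefficients, and the last becomes linear in $u$ after the substitution $v\mapsto v+cy$. Hence the topological degree is $3$.
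\end{proof}

\end{document}
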